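\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem*{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Analyticity of the ground states of quantum lattice systems with a stable spectral gap}
\author{Claude}
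\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For finite-range quantum spin Hamiltonians, in any dimension, whose spectral gap survives small self-adjoint quasi-local perturbations, it is shown that the gap also survives small \emph{complex} finite-range perturbations. The ground-state energy per site and all local expectations are then analytic in the couplings, with a radius of convergence independent of the volume. The Hamiltonian need not be frustration free or close to a solvable model, and it may be topologically ordered. Stability cannot be replaced by a gap along the path of couplings: we exhibit a uniformly gapped path whose perturbation series diverges. Applications include an exponential bound on the ground-state splitting of commuting topological models, and a polynomial-time classical algorithm along stable paths that start at a product state. The proof is an iterative block-diagonalization by strictly local, non-unitary conjugations, whose generators are extrapolated from self-adjoint problems.
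\end{abstract}

\section{Introduction}

In this paper we compare the two customary descriptions of a quantum phase transition. In the first, a transition is a point where the ground-state energy per site, or a local expectation, fails to be analytic in the couplings. In the second, it is a point where the spectral gap closes. It is commonly assumed that there is no singularity inside a gapped phase, and series expansions for such phases rely on this. Ordinary perturbation theory does not prove it, because the radius of convergence it provides is inversely proportional to the volume. We prove it for every finite-range Hamiltonian whose gap is \emph{stable}, that is, for the interior points of a gapped phase. We also show that it is false if the gap is only known to stay open along the given path of couplings.

Our analysis starts from the local Lie-Schwinger method of Fr\"ohlich and Pizzo \cite{FP}, in the form used by Del Vecchio, Fr\"ohlich, Pizzo and Ranallo for the $XXZ$ chain \cite{DFPR}. There, each potential is block-diagonalized by a \emph{strictly local} conjugation supported in an \emph{enlargement} of the support of the potential, relative to a Hamiltonian that includes the potentials treated earlier. What the enlargement fails to remove is passed on to a later step. Strict locality is what makes this scheme useful for complex couplings, where the conjugations are not unitary and may amplify a tail exponentially in its volume. Two further ingredients are needed here: a way to find the generators without any knowledge of the excited states, and a way to turn a small off-diagonal block into a small quasi-local operator.

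To our knowledge, analyticity uniformly in the volume has so far been proven only near special reference models. These include systems with classical or product ground states \cite{KT,Y,BDL,DS,DFPRo}, chains with matrix product ground states \cite{Y,SW}, gapped free fermions \cite{GMP}, and some commuting models \cite{Kl}. The closest in method are \cite{DFPRo} and the KAM scheme of De Roeck and Sch\"utz \cite{DS}, both of which treat complex perturbations of non-interacting spins. For general gapped systems the available tool is the spectral flow \cite{HW,BMNS}. It yields smoothness in the couplings (see also \cite{KS}), but it is tied to self-adjoint Hamiltonians. Harley and Christandl \cite{HC} recently used it to establish an approximate analyticity, sufficient for extrapolation to accuracy $\eta$ from couplings of size $1/\mathrm{polylog}(1/\eta)$. We obtain exact analyticity in a fixed complex neighbourhood.

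Stability of the gap is known for frustration-free models with local topological order \cite{BHM,MZ,NSY2,NSY3}, a class to which the AKLT models on the hexagonal and Lieb lattices were recently added \cite{JNY}. These proofs do not show that perturbation theory converges. Our theorem uses their conclusion as its only input; see Proposition \ref{nsy}.

\subsection{Definition of the model}

Let $\Lambda$ be a finite or countable metric space in which distinct sites are at distance at least $1$. We write $b_x(r)$ for the closed ball, and assume that every ball of radius $2r$ is covered by $\kappa$ balls of radius $r$, where $\kappa\geq2$. Subsets of a Euclidean lattice and discrete tori are examples. With $d:=\log_2\kappa$ we have $|b_x(r)|\leq Cr^d$ for $r\geq1$. Each site carries a finite-dimensional Hilbert space, $\cA_X$ is the algebra of operators supported in $X$, and $\cA$ is the quasi-local algebra. We are given $r_0\geq1$ and
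\begin{equation}
h_x=h_x^*\in\cA_{b_x(r_0)}\,,\qquad \|h_x\|\leq1\,,\qquad x\in\Lambda\,.
\end{equation}
Two settings are treated together:
\begin{itemize}
\item[i)] $\Lambda$ is finite, and $H=\sum_xh_x$ acts on the tensor product $\cH$;
\item[ii)] $\Lambda$ is infinite, and $H$ is the Hamiltonian on the GNS space $\cH$ of a ground state.
\end{itemize}
In both, a local operator $A$ preserves the domain of $H$, and $[H,A]=\sum_x[h_x,A]$.

\subsubsection{Stable Hamiltonians}

For $A\in\cA$, let $\tail_x(A,r)$ be the norm distance from $A$ to $\cA_{b_x(r)}$. An \emph{interaction} is a family $\Phi=(\Phi_x)_{x\in\Lambda}$ in $\cA$ with finitely many non-zero members. We also write $\Phi$ for the operator $\sum_x\Phi_x$, and call the interaction self-adjoint if every $\Phi_x$ is. For $0<\theta<1$ we set
\begin{equation}
\|\Phi\|_\theta:=\sup_x\,\max\Big\{\|\Phi_x\|\,,\ \sup_{r\geq1}e^{r^\theta}\tail_x(\Phi_x,r)\Big\}\,.
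\end{equation}

\begin{defn}\label{stable}
$H$ is \emph{$(\theta,\gamma,\varepsilon)$-stable} if there is an integer $k\geq1$ such that:
\begin{itemize}
\item[1)] for every self-adjoint interaction with $\|\Phi\|_\theta\leq\varepsilon$, the bottom of the spectrum of $H+\Phi$ consists of $k$ eigenvalues, counted with multiplicity, and the rest lies at least $\gamma$ above all of them;
\item[2)] for $\Phi=0$ these $k$ eigenvalues lie in an interval of length $\gamma/2$.
\end{itemize}
We denote by $P$ the corresponding rank-$k$ spectral projection of $H$, and set $Q:=1-P$.
\end{defn}

Condition 2) is empty if $k=1$. If the gap stays above $\gamma$ in a neighbourhood of $H$ in the usual topology of interactions decaying faster than every power, then 1) holds for every $\theta$. The following is a case of \cite[Theorem 2.7]{NSY3}, where the threshold depends on the perturbation only through its norm.

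\begin{prop}[Nachtergaele, Sims, Young]\label{nsy}
Let $\Lambda$ be a hypercubic lattice with the sup-distance, let $h_x\geq0$, and let $H$ be the GNS Hamiltonian of a state $\omega$ with $\omega(h_x)=0$ for all $x$. Assume that $H$ has a gap $\gamma_0>0$, and that the gap above zero of the Hamiltonian of $b_x(m)$ is at least an inverse power of $m$. Assume also that the projection $P_{x,m}$ onto the kernel of the latter satisfies
\[
\|P_{x,m}AP_{x,m}-\omega(A)P_{x,m}\|\leq\|A\|\,|b_x(l)|\,G(m-l)\,,\qquad A\in\cA_{b_x(l)}\,,\quad l\leq m\,,
\]
with $G$ decaying faster than every power. Then, for all $\theta\in(0,1)$ and $\gamma<\gamma_0$, there is an $\varepsilon>0$ such that $H$ is $(\theta,\gamma,\varepsilon)$-stable, with $k=1$.
\end{prop}

\subsection{Statement of the main result and organization of the paper}

\begin{main}
For all $\kappa,r_0$ and $\gamma>0$ there is a $\theta\in(0,1)$, and for all $\varepsilon>0$ and $r_1\geq1$ there is then a $t_0\in(0,1)$, both independent of $\Lambda$ and $k$, such that (a) and (b) hold. Here $H$ is any $(\theta,\gamma,\varepsilon)$-stable Hamiltonian, and $V$ is any finite sum
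\begin{equation}\label{pert}
V=\sum_xv_x\,,\qquad v_x\in\cA_{b_x(r_1)}\,,\qquad\|v_x\|<t_0\,,
\end{equation}
not necessarily self-adjoint.
\begin{itemize}
\item[(a)] The spectrum of $H+V$ consists of $k$ eigenvalues, counted with algebraic multiplicity, and of a remainder whose real part exceeds theirs by at least $\gamma$. The Riesz projection $P(V)$ of these eigenvalues is holomorphic in the $v_x$.
\item[(b)] The holomorphic functions $\omega_V(A):=k^{-1}\Tr(P(V)A)$ and $E(V):=k^{-1}\Tr((H+V)P(V))$ satisfy
\begin{equation}\label{mainbound}
|\omega_V(A)|\leq e^{|X|}\|A\|\quad(A\in\cA_X)\,,\qquad|E(V)-E(0)|\leq C\sum_x\|v_x\|\,,
\end{equation}
where $C$ depends only on $\kappa$ and $r_1$.
\end{itemize}
The stability assumption cannot be replaced by a gap for real values of the coupling:
\begin{itemize}
\item[(c)] There is a nearest-neighbour spin-$\frac12$ chain, with Hamiltonian quadratic in a parameter $t$, that has a simple ground state and a gap at least $\frac12$ for every length and all $t\in[-1,1]$, while the perturbation series of its energy per site at $t=0$ has radius of convergence zero.
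\end{itemize}
\end{main}

From now on, ``stable'' refers to the value of $\theta$ in the Theorem.

\begin{cor}[Thermodynamic limit]\label{limit}
Let $H_n$ be Hamiltonians that are stable with common constants. Let $V_n(u)$ be finite sums of terms $v_x\in\cA_{b_x(r_1)}$ that vanish at $u=0$ and are holomorphic and uniformly bounded in a fixed neighbourhood of $0\in\mathbb{C}^m$. Then the perturbation series of $\omega_{V_n(u)}(A)$ for local $A$, and in setting i) that of the energy per site, converge in a polydisc independent of $n$ and $A$. Every limit of these functions as $n\to\infty$, for real $u$, extends holomorphically to the polydisc, and its Taylor coefficients are the limits of theirs.
\end{cor}

In particular, this holds for all the models of Proposition \ref{nsy}, as the perturbed region grows to the whole lattice.

\begin{cor}[Topological degeneracy]\label{split}
Let $\Lambda$ be finite and $H$ stable. Assume that the $h_x$ are commuting projections with common kernel $P\cH$, and that $PAP\in\mathbb{C}P$ whenever the support of $A$ has diameter at most $L$. If $V$ in \eqref{pert} is self-adjoint and $\|v_x\|\leq t<t_0$, then the $k$ lowest eigenvalues of $H+V$ differ by at most
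\[
8\,|\Lambda|\,(t/t_0)^{L/(2r_1+6r_0)}\,.
\]
\end{cor}

\begin{cor}[Classical computation]\label{algo}
Let $\Lambda$ be finite, with bounded site dimensions. Let $H(u)=\sum_xh_x(u)$, $u\in[0,1]$, be stable with $k=1$ and common constants. Assume that the $h_x(u)$ are polynomials of bounded degree, and that $h_x(0)$ is a diagonal matrix acting on the site $x$ only. Then the ground-state expectation at $u=1$ of any $A\in\cA_{b_x(r_0)}$ can be computed to within $\eta\|A\|$, $0<\eta<1$, in $C\eta^{-C}$ arithmetic operations, with $C$ independent of $\Lambda$. Hence the ground-state energy can be computed to within $\eta$ in a number of operations polynomial in $|\Lambda|/\eta$.
\end{cor}

\begin{rem}
The bound in Corollary \ref{split} has the form predicted by formal perturbation theory \cite{Ki}. The general stability proofs \cite{BHM,MZ,NSY2} give bounds that are subexponential in $L$. Exponential bounds are known for stabilizer codes \cite{YL,DKLOR}; see also \cite{Kl}. As for Corollary \ref{algo}, polynomial time was obtained in \cite{BDL} for weak interactions. Along a gapped path in two or more dimensions, simulating the spectral flow as in \cite{O} takes a time quasi-polynomial in $1/\eta$.
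\end{rem}

\begin{rem}
The proof uses condition 1) only for perturbations that commute with $P$, but it needs them to have stretched-exponential tails with a small exponent $\theta$. We do not know whether stability under exponentially decaying perturbations suffices. We make no attempt to optimize $t_0$.
\end{rem}

\noindent{\bf Summary of contents.} In Sect.~\ref{strategy} we fix the scales and describe the flow and the two obstacles it meets. The algorithm is defined in Sect.~\ref{algorithm}. In Sect.~\ref{control} we control it and prove parts (a) and (b). The corollaries and part (c) are proven in Sect.~\ref{applications}.

\medskip
\noindent{\bf Notation}

\smallskip\noindent
1) In Sects.~\ref{strategy}--\ref{control}, $C$ and $c$ are positive constants that depend only on $\kappa,r_0,r_1,\gamma$.

\smallskip\noindent
2) $\Pi_{x,r}(A)$ is an element of $\cA_{b_x(r)}$ nearest to $A$ in norm.

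\smallskip\noindent
3) $\alpha^K_t(A):=e^{itK}Ae^{-itK}$, \ $\re A:=(A+A^*)/2$, \ $\im A:=(A-A^*)/2i$.

\section{Proof strategy}\label{strategy}

\subsection{Locality bounds and length scales}

We need the Lieb-Robinson bound in the following form.

\begin{lem}\label{LR}
There are $v,C_0$, depending only on $\kappa$ and $r_0$, and for each $\theta\in(0,1)$ an $\varepsilon_\theta\in(0,1)$, such that for $R,r\geq1$, $A\in\cA_{b_x(R)}$, and self-adjoint $\Phi$ with $\|\Phi\|_\theta\leq\varepsilon_\theta$,
\begin{align}
\tail_x(\alpha^H_t(A),R+r)&\leq C_0R^d\|A\|\,e^{v|t|-r}\,,\label{LR0}\\
\tail_x(\alpha^{H+\Phi}_t(A),R+r)&\leq C_0R^d\|A\|\,e^{v|t|-r^\theta/2}\,.\label{LR1}
\end{align}
\end{lem}

\begin{proof}
By telescoping, $\Phi_x$ is a sum over $m\geq1$ of self-adjoint terms satisfying
\begin{equation}\label{telescope}
\Phi_{x,m}\in\cA_{b_x(m)}\,,\qquad\|\Phi_{x,m}\|\leq6\,\|\Phi\|_\theta\,e^{-m^\theta}\,.
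\end{equation}
Apply the Lieb-Robinson bound and the local approximation by conditional expectations \cite[Sects.~3 and 4]{NSY1}, with the decay functions $F(r)=e^{-r}(1+r)^{-d-2}$ and $F(r)=e^{-r^\theta/2}(1+r)^{-d-2}$, respectively. The growth rate in $|t|$ is twice the product of the convolution constant of $F$ and the $F$-norm of the interaction. The convolution constant and the $F$-norm of $(h_x)$ are bounded independently of $\theta$. By \eqref{telescope}, and since $2^{-\theta}>\frac12$, the $F$-norm of $\Phi$ in the second case is at most $1$ if $\varepsilon_\theta$ is small.
\end{proof}

Since $v$ does not depend on $\theta$, we may define
\begin{equation}
\lambda:=\frac{2(v+1)^2}{\gamma^2}+4\,,\qquad\mu:=2\lambda+2\,,\qquad\beta:=16\kappa^4\,,\qquad\beta^\theta:=1+\frac1{8\mu}\,.
\end{equation}
The last equation fixes $\theta$, and $\theta<\frac1{10}$. Decreasing $\varepsilon$, we assume $\varepsilon\leq\varepsilon_\theta$. The scales are
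\begin{equation}\label{scales}
R_j:=\beta^jR_0\,,\qquad n_j:=R_j^\theta/\lambda\,,\qquad\tau_j:=e^{-\mu n_j}\,,\qquad\delta_j:=\tau_je^{-n_j/4}\,,
\end{equation}
so that $\tau_{j+1}=\tau_je^{-n_j/8}$. The length $R_0\geq4\max\{r_0,r_1\}$ is taken large, depending only on $\kappa,r_0,r_1,\gamma,\varepsilon$, and $t_0:=\tau_0$. We use without further comment that $R_j$ is a fixed power of $\lambda n_j$, so that factors $CR_j^C$ are at most $e^{n_j/100}$. We also use that $\tau_j^3\geq e^{-R_j^{1/4}}$.

\subsection{Outline of the flow}

After $j$ steps, $H+V$ has been conjugated to $H+N_j+V_j$. The terms of $N_j$ commute with $P$, and those of $V_j$ have norm at most $\tau_j$. Both have tails, but the terms of the sum $N_j+V_j$ are supported in balls of radius $R_j$. Only this sum is ever conjugated.

To perform the next step we need, for an operator $A$ supported in $b_x(R_j)$, a generator $Z$ supported in the enlarged ball $b_x(2R_j)$ such that
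\begin{equation}\label{homological}
A-[H+N_j,Z]\quad\text{nearly commutes with }P\,.
\end{equation}
The gain required in one step is only $e^{-n_j/8}$, a small power of $\tau_j$. We can also afford a generator whose norm exceeds $\|A\|$ by a small power of $e^{n_j}$, because the errors this causes are quadratic in $\tau_j$.

\subsection{Non-self-adjoint reference Hamiltonians}

For a gapped self-adjoint Hamiltonian, \eqref{homological} is solved by averaging the dynamics of $A$ in time \cite{H,HW}. But $N_j$ is not self-adjoint, so there is no Lieb-Robinson bound for $H+N_j$. This is the point at which stability enters. The real and imaginary parts of $N_j$ commute with $P$ separately. Hence the operators $H+\re N_j+s\im N_j$ are gapped, with the \emph{same} projection $P$, for $s$ in a long real interval. We solve \eqref{homological} at about $2n_j$ real points and extrapolate polynomially to $s=i$. The full solutions need not be holomorphic in $s$ with useful bounds. Their off-diagonal blocks, however, are close to bounded holomorphic functions, and only these blocks matter.

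\subsection{Small blocks and small operators}

The extrapolation leaves a local operator $B$ for which $\|[B,P]\|$ is small. To iterate, we need $B$ to be close \emph{in norm} to a quasi-local operator that commutes with $P$. In \cite{DFPR} the local ground-state projections serve this purpose, but for a frustrated Hamiltonian no such projections are at hand. We construct a substitute adapted to the given $B$. The result, Lemma \ref{rectify}, is a quantitative and local relative of Kadison's transitivity theorem.

\section{The block-diagonalization algorithm}\label{algorithm}

\subsection{Conjugation formulae}\label{formulae}

Fix a step $j$ and a site $x$, and write $R,n,\tau,\delta$ for the quantities in \eqref{scales}.

\medskip\noindent
1) \emph{The generator.} Let $N$ be an interaction and $A\in\cA_{b_x(R)}$. Put
\begin{equation}
K(s):=H+\re N+100\,s\im N\,,\qquad s_*:=i/100\,,
\end{equation}
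so that $K(s_*)=H+N$. Let $g$ be the centered Gaussian probability density of variance $\sigma^2:=2n/\gamma^2$. For real $s$ define
\begin{equation}
Z(s):=-i\int dt\,g(t)\int_0^t du\,\alpha^{K(s)}_u(A)\,.
\end{equation}
This operator is norm-differentiable under $\alpha^{K(s)}$, so it preserves the domain of $H$, and
\begin{equation}\label{realsol}
[K(s),Z(s)]=A-\int dt\,g(t)\,\alpha^{K(s)}_t(A)\,.
\end{equation}
Let $\nu:=\lceil2n\rceil$, and let $s_1,\dots,s_\nu\in[-1,1]$ be the zeros of the Chebyshev polynomial $T_\nu$. With the Lagrange weights $c_l$ at the point $s_*$ we set
\begin{equation}\label{defZ}
\cZ_{j,x}(N;A):=\sum_{l=1}^\nu c_l\,\Pi_{x,2R}(Z(s_l))\,,\qquad c_l:=\frac{T_\nu(s_*)}{(s_*-s_l)\,T_\nu'(s_l)}\,.
\end{equation}

\noindent
2) \emph{The diagonal part.} We use energy filters for $H$, as in \cite{BMNS}. The filter with symbol $a(E)=\int dt\,w(t)e^{itE}$ is the map $O\mapsto\int dt\,w(t)\alpha_t^H(O)$. It multiplies the part of $O$ that raises the energy by $E$ by the factor $a(E)$. Fix a real even function $\chi$ that equals $1$ on $[-\frac\gamma2,\frac\gamma2]$, vanishes outside $(-\gamma,\gamma)$, and satisfies $|\chi^{(m)}|\leq C^{m+1}(m!)^2$. Let $\chi_-$ be $1-\chi$ on the negative axis and $0$ on the positive axis.

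Let $\cF_0$ be the filter with symbol $\chi$. For local $O$, let $\cF_-O$ be the filter with symbol $\chi_-(E)/E^2$ applied to $[H,[H,O]]$. The $m$-th derivatives of both symbols have $L^1$-norm at most $C^{m+1}(m!)^2$, so both kernels obey
\begin{equation}\label{kernel}
|w(t)|\leq Ce^{-c\sqrt{|t|}}\,.
\end{equation}
The gap of $H$ and condition 2) of Definition \ref{stable} give
\begin{equation}\label{filters}
[\cF_0O,P]=0\,,\qquad(\cF_0O)P=POP\,,\qquad(\cF_-O)P=0\,.
\end{equation}
Moreover $(\cF_0O)^*=\cF_0(O^*)$ and, since $\chi(E)+\chi_-(E)+\chi_-(-E)=1$,
\begin{equation}\label{resolution}
O=\cF_0O+\cF_-O+(\cF_-O)^*\qquad\text{if }O=O^*\,.
\end{equation}
Fix a smooth $f:\mathbb{R}\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $B\in\cA_{b_x(4R)}$ define
\begin{equation}\label{defS}
B':=\Pi_{x,5R}(B-\cF_0B)\,,\quad M:=B'^*B'+B'B'^*\,,\quad S:=\frac{(\cF_0M)^2+(\cF_-M)^*\cF_-M}{(8\delta^2)^2}\,,
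\end{equation}
and, with $p:=f(S)$,
\begin{equation}\label{defR}
\cR_{j,x}(B):=\cF_0B+(1-p)B'(1-p)\,.
\end{equation}

\noindent
3) \emph{The conjugation.} Let $Z_x\in\cA_{b_x(2R)}$, $x\in\Lambda$, be given, with finitely many non-zero. Choose a maximal set of \emph{centers} at mutual distances greater than $R$, and assign each site to a center within distance $R$. The sum of the $Z_x$ assigned to a center $y$ is supported in $b_y(3R)$. A ball of radius $6R$ contains at most $\kappa^4$ centers. We can therefore colour the centers with $\kappa^4$ colours so that balls $b_y(3R)$ of equal colour are disjoint. If $Z^{(a)}$ is the sum of the $Z_x$ assigned to centers of colour $a$, we set
\begin{equation}\label{defG}
G:=e^{-Z^{(1)}}e^{-Z^{(2)}}\cdots e^{-Z^{(\kappa^4)}}\,.
\end{equation}
Each factor is a product of commuting operators supported in disjoint balls. Hence, for $O\in\cA_X$, the operator $G^{-1}OG$ is supported within distance $6\kappa^4R$ of $X$, and only the $Z_x$ with $x$ in this neighbourhood contribute to it. If $\zeta$ is the sum of their norms, expanding the exponentials gives
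\begin{equation}\label{conj}
\|G^{-1}OG\|\leq e^{2\zeta}\|O\|\,,\qquad\Big\|G^{-1}OG-O-\sum_x[Z_x,O]\Big\|\leq(e^{2\zeta}-1-2\zeta)\,\|O\|\,.
\end{equation}

\subsection{Definition and consistency of the algorithm}

\begin{defn}\label{flow}
Set $W_{0,x}:=v_x$ and $N_{0,x}:=0$. Given the interactions $W_j$ and $N_j$, put $V_j:=W_j-N_j$, $H_j:=H+W_j$, and $h_{j,x}:=h_x+W_{j,x}$. Then:
\begin{itemize}
\item[a)] $A_{j,x}:=\Pi_{x,R_j}(V_{j,x})$ and $Z_{j,x}:=\cZ_{j,x}(N_j;A_{j,x})$, and $G_j$ is built from the $Z_{j,x}$ by \eqref{defG};
\item[b)] $W_{j+1,x}:=W_{j,x}-[H_j,Z_{j,x}]+\Xi_{j,x}$, where
\[
\Xi_{j,x}:=G_j^{-1}h_{j,x}G_j-h_{j,x}-\sum_y[Z_{j,y},h_{j,x}]\,;
\]
\item[c)] $B_{j,x}:=A_{j,x}-[H_j,Z_{j,x}]$, \ $D_{j,x}:=\cR_{j,x}(B_{j,x})$, and $N_{j+1,x}:=N_{j,x}+D_{j,x}$.
\end{itemize}
Finally, $U_0:=1$ and $U_{j+1}:=U_jG_j$.
\end{defn}

\begin{thm}\label{consistency}
For all $j$, the operator $W_{j,x}$ is supported in $b_x(R_j)$, the operator $B_{j,x}$ is supported in $b_x(4R_j)$, and
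\begin{align}
H_j&=U_j^{-1}(H+V)U_j\,,\label{similar}\\
V_{j+1,x}&=(V_{j,x}-A_{j,x})+(B_{j,x}-D_{j,x})+\Xi_{j,x}\,.\label{newV}
\end{align}
Moreover, $W_{j,x}$, $N_{j,x}$ and $Z_{j,x}$ vanish unless $x$ is within distance $R_j$ of $\{y:v_y\neq0\}$.
\end{thm}

\begin{proof}
We use induction on $j$. The terms $h_{j,y}$ that meet $b_x(2R_j)$ are supported in $b_x(4R_j)$, hence so is $[H_j,Z_{j,x}]$. The operator $\Xi_{j,x}$ is supported in a ball of radius $(1+6\kappa^4)R_j\leq R_{j+1}$ around $x$. Summing b) over $x$ gives
\[
W_{j+1}-W_j=\sum_x\big(G_j^{-1}h_{j,x}G_j-h_{j,x}\big)=G_j^{-1}H_jG_j-H_j\,,
\]
which proves \eqref{similar}. Equation \eqref{newV} follows by subtracting c) from b). Finally, $Z_{j,x}$ and $D_{j,x}$ vanish if $V_{j,x}$ does, and $\Xi_{j,x}$ vanishes unless $x$ is within distance $5R_j$ of some $y$ with $Z_{j,y}\neq0$.
\end{proof}

\section{Operator norms and control of the flow}\label{control}

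We first deduce from stability a gap estimate for the complex Hamiltonians $K(s)$. We then estimate the maps $\cZ$ and $\cR$, and combine the results in an induction.

\subsection{Gap estimates}

Call an interaction $N$ \emph{admissible} if $[N,P]=0$ and $\|N\|_\theta\leq\varepsilon/301$. Let $\mathfrak{B}$ be the space of operators from $P\cH$ to $Q\cH$, with the operator norm. For admissible $N$, the operator $K(s)$ commutes with $P$, and we define
\[
\mathcal{L}(s)Y:=K(s)Y-YK(s)
\]
for those $Y\in\mathfrak{B}$ whose range lies in the domain of $H$.

\begin{lem}\label{gap}
Let $N$ be admissible.
\begin{itemize}
\item[(i)] For $s\in[-3,3]$, the spectrum of $K(s)$ on $Q\cH$ lies at least $\gamma$ above its spectrum on $P\cH$.
\item[(ii)] For $|\re s|<3$, the inverse $\mathcal{L}(s)^{-1}$ exists, is holomorphic in $s$, and has norm at most $1/\gamma$.
\item[(iii)] For $|\re s|<3$ and $Y$ in the domain of $\mathcal{L}(s)^2$, we have $\|\mathcal{L}(s)Y\|^2\leq4\,\|Y\|\,\|\mathcal{L}(s)^2Y\|$.
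\end{itemize}
\end{lem}

\begin{proof}
(i) The interaction $\Phi=\re N+100s\im N$ is self-adjoint, commutes with $P$, and has $\|\Phi\|_\theta\leq\varepsilon$. By stability, the spectral projection $P_u$ of the $k$ lowest eigenvalues of $H+u\Phi$ is norm-continuous in $u\in[0,1]$. It commutes with $P$, so $\Tr(P_uP)$ is an integer and therefore constant. Hence $P_1=P$.

(ii) The difference $K(s)-K(\re s)$ is bounded and anti-self-adjoint. Let $e$ be the largest eigenvalue of $K(\re s)$ on $P\cH$. For $u\geq0$, the norm of $e^{uK(s)}$ on $P\cH$ is then at most $\exp(ue)$, and by (i) the norm of $e^{-uK(s)}$ on $Q\cH$ is at most $\exp(-u(e+\gamma))$. Thus $Y\mapsto e^{-uK(s)}Ye^{uK(s)}$ is a semigroup on $\mathfrak{B}$ of norm at most $e^{-\gamma u}$. It is strongly continuous because $k<\infty$, and its generator is $-\mathcal{L}(s)$. Integration over $u$ yields the inverse and its bound. The inverse is holomorphic because $\mathcal{L}(s)-\mathcal{L}(0)$ is bounded and linear in $s$.

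(iii) This is the inequality of Kallman and Rota \cite{KR}. Taylor's formula for the semigroup gives $u\|\mathcal{L}Y\|\leq2\|Y\|+\frac12u^2\|\mathcal{L}^2Y\|$, and one optimizes over $u>0$.
\end{proof}

\subsection{Estimates of the effective potentials and main theorem}

\subsubsection{Extrapolated generators}

\begin{lem}\label{solver}
Let $N$ be admissible, $A\in\cA_{b_x(R)}$, and $Z:=\cZ_{j,x}(N;A)$. Then
\[
\|Z\|\leq e^{n/20}\|A\|\,,\qquad\big\|\big[A-[H+N,Z],\,P\big]\big\|\leq e^{-n/3}\|A\|\,.
\]
\end{lem}

\begin{proof}
We suppress the common factor $\|A\|$ in all bounds. Put $X(s):=\mathcal{L}(s)^{-1}(QAP)$.

\medskip\noindent
\emph{Real values of $s$.} Let $s\in[-1,1]$. Clearly $\|Z(s)\|\leq\sigma$. By \eqref{LR1}, the inequality $|t|\leq e^{|t|}$, and the choice of $\lambda$,
\begin{equation}\label{tailZ}
\tail_x(Z(s),2R)\leq CR^d\,e^{(v+1)^2\sigma^2/2-\lambda n/2}=CR^de^{-2n}\leq e^{-n}\,.
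\end{equation}
Next consider the block $\int dt\,g(t)\,Q\alpha^{K(s)}_t(A)P$. By Lemma \ref{gap}(i), it depends on $\hat g(E)=e^{-\sigma^2E^2/2}$ only through the values for $E\geq\gamma$. We may therefore replace $\hat g(E)$ by $\hat g(\gamma+|E-\gamma|)$. Since $\sigma\gamma\geq1$, the even function $u\mapsto\hat g(\gamma+|u|)$ is convex and decreasing on $[0,\infty)$. By P\'olya's criterion it is the Fourier transform of a non-negative function with integral $\hat g(\gamma)=e^{-n}$. So the block has norm at most $e^{-n}$. Now \eqref{realsol} and Lemma \ref{gap}(ii) give
\begin{equation}\label{nodes}
\|QZ(s)P-X(s)\|\leq e^{-n}/\gamma\,.
\end{equation}

\noindent
\emph{Extrapolation.} We have $|T_\nu(s_*)|\leq e^{\nu/100}$, $|T_\nu'(s_l)|\geq\nu$, and $|s_*-s_l|\geq1/100$. Hence
\begin{equation}\label{weights}
\sum_l|c_l|\leq100\,e^{\nu/100}\leq Ce^{n/50}\,,
\end{equation}
and the bound on $\|Z\|$ follows. On the circle $|z|=2$ we have $|T_\nu(z)|=2^{\nu-1}\prod_l|z-s_l|\geq2^{\nu-1}$ and $\|X(z)\|\leq1/\gamma$. Therefore Hermite's remainder formula,
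\[
X(s_*)-\sum_lc_lX(s_l)=\frac1{2\pi i}\oint_{|z|=2}\frac{T_\nu(s_*)}{T_\nu(z)}\,\frac{X(z)}{z-s_*}\,dz\,,
\]
bounds the left side by $Ce^{\nu/100}2^{-\nu}\leq Ce^{n/50-n}$. Together with \eqref{tailZ}--\eqref{weights}, this shows that $Y:=X(s_*)-QZP$ satisfies
\begin{equation}\label{smallY}
\|Y\|\leq Ce^{n/50-n}\,.
\end{equation}

\noindent
\emph{The residual.} Write $K:=H+N$ and $F:=A-[K,Z]$. Decompose $K$ into the $h_y$ and terms as in \eqref{telescope}. At most $C(R'+m)^d$ balls of radius $m$ meet a given ball of radius $R'$. Hence the series for $[K,Z]$ and $[K,[K,Z]]$ converge absolutely. Since $H$ is closed, $F$ preserves its domain, and
\[
\|[K,F]\|\leq CR^{2d}(1+\|Z\|)\leq e^{n/10}\,.
\]
Now $\mathcal{L}(s_*)Y=QFP$ and $\mathcal{L}(s_*)^2Y=Q[K,F]P$. By \eqref{smallY} and Lemma \ref{gap}(iii), $\|QFP\|\leq e^{-n/3}$.

For the other block, note that $F^*=A^*-[K(\bar s_*),-Z^*]$, and that $-Z^*$ is of the form \eqref{defZ} with $A^*$ and $\bar s_*$ in place of $A$ and $s_*$. The same argument gives $\|QF^*P\|\leq e^{-n/3}$. The norm of $[F,P]$ is the larger of these two norms.
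\end{proof}

\subsubsection{Removal of the off-diagonal part}

\begin{lem}\label{rectify}
Let $B\in\cA_{b_x(4R)}$ satisfy $\|B\|\leq1$ and $\|[B,P]\|\leq\delta$. Then $D:=\cR_{j,x}(B)$ commutes with $P$, and
\[
\|B-D\|\leq13\,\delta\,,\qquad\tail_x(D,r)\leq e^{-r^{1/4}}\quad\text{for }r\geq16R\,.
\]
\end{lem}

\begin{proof}
Split the time integral at $|t|=r/2v$, and use \eqref{LR0} and \eqref{kernel}. For $O\in\cA_{b_x(R')}$ and either of the two kernels $w$, this gives
\begin{equation}\label{filtertail}
\tail_x\Big(\int dt\,w(t)\,\alpha_t^H(O),\,R'+r\Big)\leq CR'^d\,\|O\|\,e^{-c\sqrt r}\,.
\end{equation}
In particular $\|B-\cF_0B-B'\|\leq CR^de^{-c\sqrt R}\leq\delta$, and $\|B'\|\leq C$. By \eqref{filters} we have $(B-\cF_0B)P=QBP$, and likewise for $B^*$. Hence $\|B'P\|$ and $\|B'^*P\|$ are at most $2\delta$, and $\|PMP\|\leq8\delta^2$.

By \eqref{filters} again, the operator $S\geq0$ in \eqref{defS} commutes with $P$ and satisfies $\|SP\|\leq1$. Therefore $pP=Pp=P$, and $D$ commutes with $P$.

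From $pSp\leq2$ we see that $(\cF_0M)p$ and $(\cF_-M)p$ have norm at most $8\sqrt2\,\delta^2$. By \eqref{resolution}, $\|pMp\|\leq36\,\delta^2$. Thus $\|B'p\|$ and $\|pB'\|$ are at most $6\delta$, and
\[
\|B-D\|\leq\delta+\|pB'+(1-p)B'p\|\leq13\,\delta\,.
\]

It remains to bound the tail. The operator $[H,[H,M]]$ is supported in $b_x(6R)$ and has norm at most $CR^{2d}$. By \eqref{filtertail}, $\tail_x(S,r)\leq C\delta^{-4}R^{5d}e^{-c\sqrt r}$ for $r\geq16R$, and the approximant may be taken self-adjoint. The Fourier representation of $f$ gives $\|f(S)-f(S')\|\leq C\|S-S'\|$ for self-adjoint $S'$. So the same bound holds for the tail of $p$, and hence for that of $D$. Since $\delta\geq e^{-R^{1/4}}$, it is at most $e^{-r^{1/4}}$.
\end{proof}

\subsubsection{Main theorems}

\begin{thm}\label{norms}
Let $H$ be stable and $V$ as in \eqref{pert}. For all $j\geq0$ and all $x$:
\begin{itemize}
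\item[S1)] $\|V_{j,x}\|\leq\tau_j$;
\item[S2)] $\|Z_{j,x}\|\leq\tau_je^{n_j/10}$;
\item[S3)] $[D_{j,x},P]=0$, \ $\|D_j\|_\theta\leq e^{-n_j}$, \ and $\tail_x(D_{j,x},r)\leq e^{-r^{1/4}}$ for $r\geq R_{j+1}$.
\end{itemize}
\end{thm}

\begin{proof}
S1) holds for $j=0$. Assume S1) in step $j$ and S3) in all earlier steps. We prove S2) and S3) in step $j$, and S1) in step $j+1$. We omit the index $j$ on the scales.

\medskip\noindent
\emph{Proof of S2).} Since $\sum_ie^{-n_i}\leq\varepsilon/301$ for large $R_0$, the interaction $N_j$ is admissible. In particular $\|h_{j,x}\|\leq2$. The operator $W_{j,x}$ is supported in $b_x(R)$, so
\begin{equation}\label{tailV}
\tail_x(V_{j,x},r)=\tail_x(N_{j,x},r)\leq j\,e^{-r^{1/4}}\qquad\text{for }r\geq R\,.
\end{equation}
Hence $\|V_{j,x}-A_{j,x}\|\leq\tau^2$ and $\|A_{j,x}\|\leq2\tau$. Lemma \ref{solver} gives S2).

\medskip\noindent
\emph{Proof of S3).} Counting the terms $h_{j,y}$ that meet $b_x(2R)$, we find
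\[
\|B_{j,x}\|\leq2\tau+CR^d\|Z_{j,x}\|\leq\tau e^{n/5}\leq1\,.
\]
Using S1) for $y\in b_x(4R)$ and \eqref{tailV} for the other sites, we get $\sum_y\|[V_{j,y},Z_{j,x}]\|\leq CR^d\tau\|Z_{j,x}\|$. Since $H_j=H+N_j+V_j$, Lemma \ref{solver} yields
\[
\|[B_{j,x},P]\|\leq2\tau e^{-n/3}+CR^d\tau^2e^{n/10}\leq\delta\,.
\]
So Lemma \ref{rectify} applies. It gives the first and the last claim in S3), and $\|D_{j,x}\|\leq\tau e^n$. For $r\leq R_{j+1}$ we have $r^\theta\leq2\lambda n$, and thus
\[
e^{r^\theta}\|D_{j,x}\|\leq e^{(2\lambda-\mu+1)n}=e^{-n}\,.
\]
For $r\geq R_{j+1}$ we have $e^{r^\theta-r^{1/4}}\leq e^{-n}$. Hence $\|D_j\|_\theta\leq e^{-n}$.

\medskip\noindent
\emph{Proof of S1).} By \eqref{conj}, with $\zeta\leq CR^d\tau e^{n/10}$, we have $\|\Xi_{j,x}\|\leq\tau^2e^n$. Now \eqref{newV} gives
\[
\|V_{j+1,x}\|\leq\tau^2+13\,\tau e^{-n/4}+\tau^2e^n\leq\tau e^{-n/8}=\tau_{j+1}\,.\qedhere
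\]
\end{proof}

\begin{thm}\label{final}
Let $H$ be stable and $V$ as in \eqref{pert}. There are an invertible $U\in\cA$ and an $N\in\cA$ commuting with $P$ such that
\begin{equation}\label{normalform}
U^{-1}(H+V)U=H+N\,,\qquad\|U^{-1}AU\|\leq e^{|X|}\|A\|\quad(A\in\cA_X)\,.
\end{equation}
Moreover, parts (a) and (b) of the Theorem hold.
\end{thm}

\begin{proof}
Let $m$ be the number of non-zero $v_x$. By Theorem \ref{consistency}, at most $CmR_j^d$ sites contribute in step $j$. By Theorem \ref{norms}, the operators $U_j$, $U_j^{-1}$ and $N_j$ therefore converge in norm, to $U$, $U^{-1}$ and $N$, and the operator $V_j$ tends to zero. Since $H$ is closed, \eqref{similar} shows that $U$ and $U^{-1}$ preserve its domain and that the identity in \eqref{normalform} holds.

Since $6\kappa^4\sum_{i<j}R_i\leq R_j$, the operator $U_j^{-1}AU_j$ is supported within distance $R_j$ of $X$. By \eqref{conj} and S2),
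\[
\|U^{-1}AU\|\leq\|A\|\exp\Big(C|X|\sum_jR_{j+1}^d\,\tau_je^{n_j/10}\Big)\leq e^{|X|}\|A\|\,.
\]
This bound does not involve $m$.

\medskip\noindent
\emph{Part (a).} Let $e$ be the largest eigenvalue of $H+\re N$ on $P\cH$. Lemma \ref{gap}(i), applied to $N_j$ at $s=0$, shows in the limit that $H+\re N\geq e+\gamma$ on $Q\cH$. So the numerical ranges and the spectra of the two blocks of $H+N$ lie in $\{\re z\leq e\}$ and $\{\re z\geq e+\gamma\}$, respectively. This proves the spectral statement, with $P(V)=UPU^{-1}$.

The operator $U$ need not be holomorphic in $V$, but $P(V)$ is. Indeed, fix $V$ and a contour in $\{\re z<e+\gamma/2\}$ around the $k$ eigenvalues. The resolvent of $H+V$ is uniformly bounded on the part of $\{\re z\leq e+\gamma/2\}$ on and outside the contour. By a Neumann series, the same is true for $H+V'$ if $V'$ is close to $V$. The Riesz integral over the contour is then holomorphic in $V'$ and has rank $k$. It encloses the $k$ eigenvalues of smallest real part, so it equals $P(V')$.

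\medskip\noindent
\emph{Part (b).} We have $\omega_V(A)=k^{-1}\Tr(PU^{-1}AU)$, so the first bound in \eqref{mainbound} follows from \eqref{normalform}. The second follows from the first by integrating the Feynman-Hellmann identity $\frac{d}{dz}E(zV)=\sum_x\omega_{zV}(v_x)$ over $z\in[0,1]$.
\end{proof}

\section{Applications and a divergent example}\label{applications}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{limit}]
By the Schwarz lemma, \eqref{pert} holds in a polydisc independent of $n$. There the functions in question are holomorphic, and they are bounded uniformly in $n$ by \eqref{mainbound}. The claims follow from the theorems of Cauchy and Vitali.
\end{proof}

\begin{proof}[Proof of Corollary \ref{split}]
We first recall why the splitting vanishes to high order. Let $q$ be the smallest integer greater than $L/(2r_1+6r_0)$. The resolvent of $H$ is a linear combination of operators $e^{isH}$, and $HP=0$. So the coefficient of $z^m$ in $P(w-H-zV)^{-1}P$ is a linear combination of products
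\begin{equation}\label{product}
P\,\alpha^H_{s_1}(v_{x_1})\cdots\alpha^H_{s_m}(v_{x_m})\,P\,.
\end{equation}
Since the $h_y$ commute, $\alpha^H_s(v_x)$ is supported in $b_x(r_1+2r_0)$. Group the factors into clusters, linking two of them if some ball $b_y(r_0)$ meets both supports. For $m<q$, each cluster has diameter at most $L$.

If no ball $b_y(r_0)$ meets the supports of both $O$ and $O'$, then $P=\prod_y(1-h_y)$ splits into a factor commuting with $O$ and a factor commuting with $O'$. Hence $POO'P=POPO'P$. It follows that \eqref{product} is a multiple of $P$ for $m<q$. By contour integration, $M_0:=PP(zV)P$ and $M_1:=P(H+zV)P(zV)P$ are multiples of $P$ up to $O(|z|^q)$. For small $z$, the $k$ eigenvalues $E_a(z)$ are those of $M_0^{-1}M_1$. Thus $E_a(z)-E(zV)=O(|z|^q)$ as $z\to0$.

By the Theorem, for every integer $l\geq1$ the function $\sum_a(E_a(z)-E(zV))^{2l}$ is holomorphic for $|z|<t_0/t$. It is bounded by $k(4|\Lambda|)^{2l}$, and it vanishes to order at least $2lq$ at the origin. At $z=1$ its terms are non-negative, so the Schwarz lemma gives
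\[
|E_a(1)-E(V)|\leq4\,k^{1/2l}\,|\Lambda|\,(t/t_0)^q\,.
\]
Let $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{algo}]
Let $\|A\|=1$, and let $F(u)$ be the expectation of $A$. Apply the Theorem at each point of $[0,1]$. The resulting extensions agree on real intervals. Hence $F$ is holomorphic and bounded in the $2\rho$-neighbourhood of $[0,1]$, with $\rho>0$ and the bound independent of $\Lambda$.

We use Barvinok's interpolation method \cite{B}. The function
\[
\varphi(z):=-\rho\log\big(1-(1-e^{-1/\rho})z\big)
\]
fixes $0$ and $1$. It maps the disc of radius $\xi:=(1-e^{-1-1/\rho})/(1-e^{-1/\rho})>1$ into this neighbourhood. So the Taylor polynomial of degree $m$ of $F\circ\varphi$, evaluated at $1$, differs from $F(1)$ by $O(\xi^{-m})$. It suffices to compute the Taylor coefficients of $F$ up to order $m=O(1+\log\frac1\eta)$ in $e^{O(m)}$ operations.

For $X\subseteq\Lambda$, let $F_X$ be the power series of the expectation for the Hamiltonian $H(0)+\sum_{x\in X}(h_x(u)-h_x(0))$. Put $w_X:=\sum_{X'\subseteq X}(-1)^{|X\setminus X'|}F_{X'}$. Then $F=\sum_Xw_X$ and $w_X=O(u^{|X|})$. Since $H(0)$ does not couple different sites, $w_X=0$ unless the support of $A$ and the balls $b_x(r_0)$, $x\in X$, form a connected family. There are $e^{O(m)}$ such sets with $|X|\leq m$, and they can be listed in as many steps. Each $F_{X'}$ that is needed is obtained to order $m$ from the Rayleigh-Schr\"odinger recursion in a space of dimension $e^{O(m)}$. For the energy, apply this to each $h_x(1)$ with accuracy $\eta/|\Lambda|$.
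\end{proof}

\subsection{A gapped path that is not analytic}

We prove part (c). The mechanism is the droplet singularity at a first-order transition, established for the classical Ising model by Isakov \cite{I}. Our path touches such a transition without crossing it. Let $q_x:=(1-\sigma_x^z)/2$ for $1\leq x\leq L$, let $q_0=q_{L+1}:=0$, and set
\begin{equation}
H_L(g,h):=\sum_{x=0}^L(q_x-q_{x+1})^2+h\sum_{x=1}^Lq_x-g\sum_{x=1}^L\sigma^x_x\,.
\end{equation}
Part (c) follows from the next two lemmas, applied to the path $H_L(at,t^2)$.

\begin{lem}
For $|g|\leq\frac14$ and $h\geq0$, the ground state of $H_L(g,h)$ is simple and the gap is at least $\frac12$.
\end{lem}

\begin{proof}
The case $g=0$ is clear, and the sign of $g$ is immaterial, so let $g>0$. By the Perron-Frobenius theorem, the ground state $\psi$ is simple and strictly positive in the $\sigma^z$-basis.

For $h=0$, pass to the $L+1$ domain-wall variables and apply a Jordan-Wigner transformation. The Hamiltonian becomes the even sector of a quadratic fermionic one. Its one-particle energies are the singular values of $1+2gJ$, with $J$ the shift matrix, so they are at least $1-2g\geq\frac12$. The vacuum is even, by continuity in $g$. This proves the claim for $h=0$.

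For $h>0$ we follow an argument of Lebowitz and Simon \cite{L,S}. For $q_X:=\prod_{x\in X}q_x$, let $\phi_X$ be the component of $q_X\psi$ orthogonal to $\psi$. Put $\Gamma_h(X,Y;s):=\langle\phi_X,e^{-s(H_L-E_L)}\phi_Y\rangle$, where $E_L$ is the ground-state energy. By the Trotter formula, this is a limit of covariances in classical Ising ferromagnets with non-negative fields. Both $q_X$ and $\sum_{x\in X}q_x-q_X$ are increasing in the $q_x$. The FKG inequality \cite{FKG}, followed by the GHS inequality \cite{GHS}, therefore gives
\[
\Gamma_h(X,X;s)\leq\sum_{x,y\in X}\Gamma_h(\{x\},\{y\};s)\leq\sum_{x,y\in X}\Gamma_0(\{x\},\{y\};s)\leq L^2e^{-s/2}\,.
\]
The vectors $\phi_X$ span the orthogonal complement of $\psi$. Letting $s\to\infty$ proves the claim.
\end{proof}

\begin{lem}
The Taylor coefficients of $E_L(at,t^2)/L$ at $t=0$ converge as $L\to\infty$. For a dense set of $a\in[0,\frac14]$, the limiting series has radius of convergence zero.
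\end{lem}

\begin{proof}
Near the origin write $E_L(g,h)=\sum_{\ell\geq1}E_{L,\ell}(h)g^{2\ell}$. The coefficients are rational in $h$. If $g$ is allowed to depend on the site, a site with $g_x=0$ stays at $q_x=0$, and the energy is additive over the two sides of it. Hence only intervals of at most $2\ell$ sites contribute to $E_{L,\ell}$, with weights that depend neither on their position nor on $L$. For $L\geq2\ell$ we thus have $E_{L,\ell}=L\,e_\ell+\tilde e_\ell$, with rational functions $e_\ell,\tilde e_\ell$ independent of $L$. This proves the convergence of the coefficients.

In the Rayleigh-Schr\"odinger expansion of order $2\ell$, an intermediate configuration has $m\leq\ell$ flipped spins. If they form $i\geq1$ intervals, its energy is $2i+hm$. At $h=-2/\ell$ this is positive, except for a single interval of length $\ell$. Such a configuration occurs only in the middle of a term in which $\ell$ different spins are flipped and then flipped back. Therefore, near $h=-2/\ell$,
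\[
E_{L,\ell}(h)=-(L-\ell+1)\,\frac{A_\ell(h)^2}{2+h\ell}+\text{regular terms}\,.
\]
Here $A_\ell(-2/\ell)>0$, since it is a sum of products of positive inverse energies. So $e_\ell$ has a pole at $-2/\ell$. These poles accumulate at $0$, and hence the double series of $\sum_\ell e_\ell(t^2)g^{2\ell}$ converges in no neighbourhood of $(g,t)=(0,0)$.

Write this series as $\sum_mp_m(g,t)$, with $p_m$ homogeneous of degree $m$. Suppose that $\sum_mp_m(a,1)t^m$ has a positive radius of convergence for all $a$ in some interval. By Baire's theorem, $|p_m(a,1)|\leq M^m$ for some $M$, all $m\geq1$, and all $a$ in a subinterval. By Bernstein's inequality for polynomials of degree $m$, all coefficients of $p_m$ are then bounded by $M'^m$ for some $M'$. So the double series converges near the origin, a contradiction.
\end{proof}

\begin{thebibliography}{DKLOR}
\small
\bibitem[B]{B} A. Barvinok, \emph{Combinatorics and Complexity of Partition Functions}, Springer (2016).
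\bibitem[BDL]{BDL} S. Bravyi, D. DiVincenzo, D. Loss, Polynomial-time algorithm for simulation of weakly interacting quantum spin systems, Commun. Math. Phys. 284 (2008).
\bibitem[BHM]{BHM} S. Bravyi, M. B. Hastings, S. Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51 (2010).
\bibitem[BMNS]{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, Automorphic equivalence within gapped phases of quantum lattice systems, Commun. Math. Phys. 309 (2012).
\bibitem[DFPR]{DFPR} S. Del Vecchio, J. Fr\"ohlich, A. Pizzo, A. Ranallo, Low energy spectrum of the XXZ model coupled to a magnetic field, arXiv:2306.02772.
\bibitem[DFPRo]{DFPRo} S. Del Vecchio, J. Fr\"ohlich, A. Pizzo, S. Rossi, Lie-Schwinger block-diagonalization and gapped quantum chains: analyticity of the ground-state energy, J. Funct. Anal. 279 (2020).
\bibitem[DKLOR]{DKLOR} W. De Roeck, V. Khemani, Y. Li, N. O'Dea, T. Rakovszky, LDPC stabilizer codes as gapped quantum phases: stability under graph-local perturbations, arXiv:2411.02384.
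\bibitem[DS]{DS} W. De Roeck, M. Sch\"utz, An exponentially local spectral flow for possibly non-self-adjoint perturbations of non-interacting quantum spins, inspired by KAM theory, arXiv:1512.07612.
\bibitem[FKG]{FKG} C. M. Fortuin, P. W. Kasteleyn, J. Ginibre, Correlation inequalities on some partially ordered sets, Commun. Math. Phys. 22 (1971).
\bibitem[FP]{FP} J. Fr\"ohlich, A. Pizzo, Lie-Schwinger block-diagonalization and gapped quantum chains, Commun. Math. Phys. 375 (2020).
\bibitem[GHS]{GHS} R. B. Griffiths, C. A. Hurst, S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, J. Math. Phys. 11 (1970).
\bibitem[GMP]{GMP} A. Giuliani, V. Mastropietro, M. Porta, Universality of the Hall conductivity in interacting electron systems, Commun. Math. Phys. 349 (2017).
\bibitem[H]{H} M. B. Hastings, Lieb-Schultz-Mattis in higher dimensions, Phys. Rev. B 69 (2004).
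\bibitem[HC]{HC} D. Harley, M. Christandl, Analogue quantum simulation with polylogarithmic interaction strengths by extrapolating within phases of matter, arXiv:2605.11285.
\bibitem[HW]{HW} M. B. Hastings, X.-G. Wen, Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance, Phys. Rev. B 72 (2005).
\bibitem[I]{I} S. N. Isakov, Nonanalytic features of the first order phase transition in the Ising model, Commun. Math. Phys. 95 (1984).
\bibitem[JNY]{JNY} T. Jackson, B. Nachtergaele, A. Young, Local topological quantum order and spectral gap stability for the AKLT models on the hexagonal and Lieb lattices, arXiv:2605.12184.
\bibitem[Ki]{Ki} A. Kitaev, Fault-tolerant quantum computation by anyons, Ann. Phys. 303 (2003).
\bibitem[Kl]{Kl} I. Klich, On the stability of topological phases on a lattice, Ann. Phys. 325 (2010).
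\bibitem[KR]{KR} R. R. Kallman, G.-C. Rota, On the inequality $\|f'\|^2\leq4\|f\|\,\|f''\|$, in \emph{Inequalities II}, Academic Press (1970).
\bibitem[KS]{KS} A. Kapustin, N. Sopenko, Local Noether theorem for quantum lattice systems and topological invariants of gapped states, J. Math. Phys. 63 (2022).
\bibitem[KT]{KT} J. R. Kirkwood, L. E. Thomas, Expansions and phase transitions for the ground state of quantum Ising lattice systems, Commun. Math. Phys. 88 (1983).
\bibitem[L]{L} J. L. Lebowitz, Bounds on the correlations and analyticity properties of ferromagnetic Ising spin systems, Commun. Math. Phys. 28 (1972).
\bibitem[MZ]{MZ} S. Michalakis, J. P. Zwolak, Stability of frustration-free Hamiltonians, Commun. Math. Phys. 322 (2013).
\bibitem[NSY1]{NSY1} B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for quantum lattice systems. Part I, J. Math. Phys. 60 (2019).
\bibitem[NSY2]{NSY2} B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for quantum lattice systems. Part II, arXiv:2010.15337.
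\bibitem[NSY3]{NSY3} B. Nachtergaele, R. Sims, A. Young, Stability of the bulk gap for frustration-free topologically ordered quantum lattice systems, Lett. Math. Phys. 114 (2024), arXiv:2102.07209.
\bibitem[O]{O} T. J. Osborne, Simulating adiabatic evolution of gapped spin systems, Phys. Rev. A 75 (2007).
\bibitem[S]{S} B. Simon, Correlation inequalities and the mass gap in $P(\phi)_2$. I, Commun. Math. Phys. 31 (1973).
\bibitem[SW]{SW} O. Szehr, M. M. Wolf, Perturbation theory for parent Hamiltonians of matrix product states, arXiv:1402.4175.
\bibitem[Y]{Y} D. A. Yarotsky, Ground states in relatively bounded quantum perturbations of classical lattice systems, Commun. Math. Phys. 261 (2006).
\bibitem[YL]{YL} C. Yin, A. Lucas, Low-density parity-check codes as stable phases of quantum matter, arXiv:2411.01002.
\end{thebibliography}

\end{document}
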